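\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}[remark]{Example}
\newtheorem*{claim*}{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Cost-subdifferentials across the cut locus]{Cost-subdifferentials across the cut locus of a general cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kim and McCann proved that, for a smooth cost on mutually cost-convex domains, condition {\bf A3W} is equivalent to the equality of cost-subdifferentials and ordinary subdifferentials. We extend this to semiconcave costs with a cut locus, conjugate points allowed, and show that the convexity hypotheses follow from {\bf A3W} as soon as the cost has one smooth, proper pair of potentials. On closed manifolds of dimension at least two the criterion is exact: the two subdifferentials agree if and only if {\bf A3W} holds and one smooth pair exists. Villani's conjecture on injectivity domains, recently proved for the squared distance on compact manifolds, thus extends to general costs and to all complete Riemannian manifolds. Examples show that {\bf A3W} alone is not enough, and that dimension one must be excluded.
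\end{abstract}

\maketitle

\section{Introduction}

A subgradient of a convex function is defined by an infinitesimal inequality, yet it always gives an affine function supporting the whole graph. In optimal transport with a cost $c$ on $M\times N$, affine functions are replaced by the mountains $-c(\cdot,y)+\mathrm{const}$, and convex functions by suprema $\phi$ of mountains. The slopes of the globally supporting mountains form the $c$-subdifferential $\partial^c\phi\subset\partial\phi$. Regularity theory for optimal maps rests on the equality of these two sets.

Kim and McCann \cite{KM1}, improving a theorem of Loeper \cite{L}, showed that equality is equivalent to the curvature condition {\bf A3W}, the weak form of the condition of Ma, Trudinger and Wang \cite{MTW}. They assume that $c$ is smooth, twisted and nondegenerate, and that each domain is cost-convex with respect to the other. On a closed manifold a twisted cost is never smooth. It has a cut locus, and the convexity needed is that of the injectivity domains, which are determined by the cost and are rarely known.

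\begin{question}\label{Q}
Let $c$ satisfy {\bf A3W} away from its cut locus, and assume no convexity. When is $\partial^c\phi=\partial\phi$ for all $c$-convex functions $\phi$?
\end{question}

For the squared distance on a compact Riemannian manifold the answer is ``always''. This was proved in the recent preprint \cite{O}, which settles Villani's conjecture that {\bf A3W} makes injectivity domains convex. The proof depends on shortening geodesics and on the Gauss lemma, and a general cost offers neither.

We treat semiconcave costs which generate a $C^2$ diffeomorphism between open sets of the cotangent bundles. No metric or Lagrangian is assumed to lie behind the cost. In this class the answer is not ``always'' (Example~\ref{E:torus}), but on closed manifolds there is exactly one obstruction: \emph{equality holds if and only if there is one pair of smooth, mutually conjugate potentials} (Theorem~\ref{T:closed}). Such a pair is also sufficient on noncompact manifolds, if it is proper (Theorem~\ref{T:main}). For the squared distance on any complete manifold, the pair $(0,0)$ will do.

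Section~\ref{S:def} contains the definitions and Section~\ref{S:main} the statements, which are compared with earlier work in Section~\ref{S:previous}. Section~\ref{S:proof} reduces Theorem~\ref{T:main} to a convexity theorem, proved in Section~\ref{S:convexity}. Section~\ref{S:closed} deals with closed manifolds, and Section~\ref{S:examples} gives applications and counterexamples.

\section{Definitions}\label{S:def}

Let $M,N$ be connected smooth manifolds without boundary, both of dimension $n\ge2$. They may be open domains in $\R^n$. Auxiliary Riemannian metrics are used for norms and Hessians. Given $c:M\times N\to\R$, we write $b=-c$ and $c^*(y,x)=c(x,y)$. Objects attached to $c^*$ carry a star. We write $\xi\perp\eta$ if the covector $\eta$ annihilates the vector $\xi$.

\begin{definition}
Let $\Sigma$ be the closure in $T^*M\times T^*N$ of the set of points $(x,D_xb,y,D_yb)$, where $(x,y)$ runs over the points of differentiability of $b$. We say that $c$ satisfies

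{\bf (B0)} if it is locally semiconcave, that is, in charts it is locally the sum of a concave and a smooth function;

{\bf (B1)} if $\Sigma$ is contained in the graph of a $C^2$ diffeomorphism $\Phi$ from an open set $\cU\subset T^*M$ onto an open subset of $T^*N$.
\end{definition}

\emph{Both conditions are assumed throughout.} They are symmetric in $x$ and $y$. They follow from {\bf A0, A1, A2} of \cite{KM1}, which make $\Sigma$ equal to the graph of a $C^3$ diffeomorphism. For half the squared distance on a complete manifold, $\Phi$ is the time-one geodesic flow followed by a change of sign.

By {\bf B0}, the projection $\Sigma\to M\times N$ is proper and onto. Moreover $p$ is a subgradient of $b(\cdot,y)$ at $x$ whenever $(x,p,y,q)\in\Sigma$.

\begin{definition}{\bf (Cut locus and $c$-exponential map)}
Let $R\subset M\times N$ be the largest open set on which $c$ is $C^2$. Its complement is the \emph{cut locus}. The \emph{injectivity domain} $I(x)$ and the set $J(x)\supset I(x)$ of \emph{minimizing covectors} are
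\[
I(x)=\{D_xb(x,y)\mid (x,y)\in R\},\qquad
J(x)=\{p\mid (x,p,y,q)\in\Sigma\text{ for some }y,q\}.
\]
Their unions over $x$ are denoted $I\subset J\subset\cU$. The \emph{$c$-exponential} $Y(x,p)\in N$ is the base point of $\Phi(x,p)$. Note that $Y$ is a submersion. A point of $\cU$ is \emph{conjugate} if $D_pY$ is singular there. On the open set $\cN$ of nonconjugate points we define a continuous field of bilinear forms by
\[
A(x,p)=-(D_pY)^{-1}D_xY,
\]
computed in normal coordinates at $x$.
\end{definition}

If $u$ is $C^2$ and $Du$ takes values in $\cU$, put $T_u(x)=Y(x,Du(x))$. Where $Du\in\cN$,
\begin{equation}\label{DT}
DT_u=D_pY\,\big(\nabla^2u-A(x,Du)\big).
\end{equation}

\begin{lemma}\label{L:regular}{\bf (Regular points)}
If a $C^2$ function touches $b(\cdot,y)$ from above at $x$, or touches $b(x,\cdot)$ from above at $y$, then $(x,y)\in R$. The cost is $C^3$ on $R$, the set $I$ is open in $\cN$, and $(x,p)\mapsto(x,Y(x,p))$ is a $C^2$ diffeomorphism from $I$ onto $R$. On $I$ we have $A(x,p)=\nabla^2_{xx}b(x,Y(x,p))$.
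\end{lemma}

\begin{proof}
By symmetry we may assume the first kind of touching, and we work in charts. The semiconvex function $b(\cdot,y)$ has a unique subgradient $p$ at $x$, and its subgradients $p'$ at nearby points $x'$ satisfy $|p'-p|\le C|x'-x|$. By {\bf B1}, only one point of $\Sigma$ lies over $(x,y)$. For each $x'$, one of the $p'$ satisfies $Y(x',p')=y$. Letting $x'\to x$ in an arbitrary direction shows that the range of $D_xY(x,p)$ lies in that of $D_pY(x,p)$. Since $Y$ is a submersion, $D_pY(x,p)$ is invertible.

By the inverse function theorem and the properness of $\Sigma\to M\times N$, the part of $\Sigma$ over a neighborhood of $(x,y)$ is the graph of a $C^2$ one-form. This form equals $Db$ almost everywhere, so $b$ is $C^3$ there. The argument applies in particular at every point of $R$. The other assertions follow from the identity $Y(x,D_xb(x,y))=y$ and its derivative in $x$.
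\end{proof}

\begin{definition}{\bf (A3W)}
Write $p_\theta=(1-\theta)p_0+\theta p_1$. The cost satisfies {\bf A3W} if $\theta\mapsto A(x,p_\theta)(\xi,\xi)$ is convex whenever $[p_0,p_1]\subset I(x)$ and $\xi\perp p_1-p_0$.
\end{definition}

When $c\in C^4(R)$ this is the usual nonnegativity of the $c$-sectional curvature on orthogonal pairs. Nothing is required on the cut locus.

\begin{definition}{\bf (CSIS and DASM)}
By a \emph{$c$-convex function} we mean $\phi=\max_{y\in\Lambda}[b(\cdot,y)-v(y)]$, where $\Lambda\subset N$ is compact and $v$ is continuous. Let $\partial\phi(x)$ be its ordinary (Fr\'echet) subdifferential. Its \emph{contact set} and \emph{$c$-subdifferential} are
\begin{align*}
G_\phi(x)&=\{y\in N\mid \phi-\phi(x)\ge b(\cdot,y)-b(x,y)\text{ on }M\},\\
\partial^c\phi(x)&=\{p\in J(x)\mid Y(x,p)\in G_\phi(x)\}\subset\partial\phi(x).
\end{align*}
Following \cite{KM1}, we name two properties.

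{\bf (CSIS)} $\partial^c\phi=\partial\phi$ for every $c$-convex $\phi$.

{\bf (DASM)} For all $x$ and $p_0,p_1\in I(x)$, the segment $[p_0,p_1]$ lies in $\cU$, and the mountains $f_\theta=b(\cdot,y_\theta)-b(x,y_\theta)$, with $y_\theta=Y(x,p_\theta)$, satisfy
\begin{equation}\label{dasm}
f_\theta\le\max[f_0,f_1]\quad\text{on }M,\qquad 0\le\theta\le1.
\end{equation}
\end{definition}

\begin{definition}{\bf (Two global hypotheses)}

{\bf (C)} All the sets $I(x)$, $J(x)$ and $I^*(y)$ are convex.

{\bf (E)} There are $u_0\in C^3(M)$ and $v_0\in C^3(N)$ such that
\[
\hat c(x,y)=c(x,y)+u_0(x)+v_0(y)
\]
is nonnegative and has a zero on every slice $\{x\}\times N$ and $M\times\{y\}$, and such that each set $\{\hat c\le r\}$ projects properly to $M$ and to $N$.
\end{definition}

If the cut locus is empty, {\bf (C)} is the mutual convexity of the domains assumed in \cite{KM1}. On closed manifolds properness is automatic, and {\bf (E)} just asks for two $C^3$ functions which are $c$-transforms of each other.

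\begin{definition}{\bf (Elliptic functions)}
A function $u\in C^3(M)$ is \emph{elliptic at $x$} if $Du(x)\in I(x)$ and $\nabla^2u(x)>A(x,Du(x))$. It is \emph{elliptic} if this holds at every point.
\end{definition}

\section{Main Results}\label{S:main}

\begin{theorem}\label{T:main}{\bf (A3W $\Leftrightarrow$ CSIS across the cut locus)}
Let $n\ge2$, and let $c$ satisfy {\bf B0}, {\bf B1} and at least one of {\bf (C)}, {\bf (E)}. Then {\bf A3W}, {\bf DASM} and {\bf CSIS} are equivalent. Moreover, {\bf (E)} and {\bf A3W} together imply {\bf (C)}.
\end{theorem}

The case of {\bf (C)} with empty cut locus is the theorem of \cite{KM1}, which is proved there in the form {\bf DASM}. The new content lies in the case {\bf (E)}, where convexity is a conclusion. On closed manifolds this hypothesis cannot be weakened.

\begin{theorem}\label{T:closed}{\bf (Closed manifolds)}
Let $M,N$ be compact, $n\ge2$, and let $c$ satisfy {\bf B0} and {\bf B1}. The following are equivalent.
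\begin{enumerate}
\item {\bf CSIS}.
\item {\bf DASM}.
\item {\bf A3W} holds and every $I(x)$ is convex.
\item {\bf A3W} holds and there is an elliptic function.
\item {\bf A3W} and {\bf (E)} hold.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:complete}{\bf (Complete manifolds)}
Let $d$ be the distance of a complete connected Riemannian manifold of dimension $n\ge2$. Let $f:\R\to\R$ be smooth and even, with $f''>0$. For $c=f(d)$, condition {\bf A3W} is equivalent to {\bf CSIS}. It implies that the image of every tangent injectivity domain under $v\mapsto f'(|v|)v/|v|$ is convex.
\end{corollary}

For $f(t)=t^2/2$ this is Villani's conjecture without compactness, curvature bounds or nonfocality.

\begin{corollary}\label{C:deform}{\bf (Deformations)}
Let $M,N$ be compact, $n\ge2$, and let $c_t$, $0\le t\le1$, satisfy {\bf B0}, {\bf A3W}, and {\bf B1} with $\cU=T^*M$. Suppose that $c_t$ depends continuously on $t$ in $C^0$, and $\Phi_t$ in $C^1_{\rm loc}$. If one $c_t$ satisfies {\bf CSIS}, then all do.
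\end{corollary}

\section{Previous results}\label{S:previous}

For smooth costs on mutually convex domains, the equivalence of {\bf A3W} and {\bf CSIS} is due to Loeper \cite{L}. His additional assumptions on the domains were removed by Kim and McCann \cite{KM1} and by Trudinger and Wang \cite{TW}. Loeper and Trudinger \cite{LT} lowered the smoothness to $C^2$, still with convex domains and no cut locus. Versions allowing a cut locus, but assuming convexity, appear in \cite[Theorem 4.10]{KM2} and \cite[Chapter 12]{V}, and for the squared distance in \cite{FRV}. Our treatment of {\bf (C)} in Section~\ref{S:proof} is a variant of these arguments. It uses the computation of \cite{KM1} and the inequality $h''\ge-C|h'|$ found in \cite{V,FRV}.

For the squared distance on compact manifolds without conjugate cut points, convexity was derived from the strong curvature condition by Loeper and Villani \cite{LV}, and from {\bf A3W} by Figalli, Gallou\"et and Rifford \cite{FGR}. The closest result to ours is the following.

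\begin{theorem}[OpenAI \cite{O}]
On a compact connected Riemannian manifold of dimension at least two, {\bf A3W} for $d^2/2$ implies {\bf CSIS} and the convexity of all injectivity domains.
\end{theorem}

We do not use this theorem, but we borrow its outline. At a first failure, one excludes conjugate points by comparing {\bf A3W} with the rate at which the Hessian would blow up. One then excludes the other cut points because a certain covering has one sheet.

In \cite{O} the continuation parameter is time along geodesics, and the Hessian in the direction not controlled by {\bf A3W} is estimated by the Gauss lemma. Here we deform the potential instead, using a regularized maximum in the spirit of Richberg \cite{R}. We choose the first failure so that it is touched by a ball of good configurations, as in Hopf's maximum principle. This leaves room to tilt the offending segment, and tilting replaces the Gauss lemma. For the squared distance, the first assertion of Lemma~\ref{L:regular} goes back to \cite{CMS}.

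\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

We begin with two observations of Loeper \cite{L}.

\begin{lemma}\label{L:easy}{\bf (CSIS $\Rightarrow$ DASM $\Rightarrow$ A3W)}
{\bf CSIS} implies {\bf DASM} and the convexity of every $J(x)$. If \eqref{dasm} holds near $x$ for every $x$ and every segment in $I(x)$, then {\bf A3W} holds.
\end{lemma}

\begin{proof}
For $p_0,p_1\in J(x)$, the covector $p_\theta$ is a subgradient of $\max[f_0,f_1]$ at $x$. This gives the first assertion. For the second, let $p_0\ne p_1$ and $\xi\perp p_1-p_0$. Take a curve through $x$ with velocity $\xi$ in the hypersurface $\{f_0=f_1\}$. The function $(1-\theta)f_0+\theta f_1-f_\theta$ is nonnegative along it, and vanishes at $x$ together with its differential. So its Hessian is nonnegative on $\xi$.
\end{proof}

\begin{proposition}\label{P:dual}{\bf (A3W $\Rightarrow$ dual DASM)}
Assume {\bf A3W}. Let $[q_0,q_1]\subset I^*(y_0)$ and $x_\theta=Y^*(y_0,q_\theta)$. Then
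\begin{equation}\label{dual}
b(x_\theta,y_1)-b(x_\theta,y_0)\le\max_{i=0,1}\,[b(x_i,y_1)-b(x_i,y_0)]
\end{equation}
for all $y_1$ near $y_0$. In particular $c^*$ satisfies {\bf A3W}. If every $I(x)$ is convex, then \eqref{dual} holds for all $y_1\in N$.
\end{proposition}

\begin{proof}
We may assume $q_0\ne q_1$ and $y_0\ne y_1$. Choose affine coordinates $(t,z)\in\R\times\R^{n-1}$ on $T^*_{y_0}N$ with $q_\theta=(\theta,0)$, and a cylinder $Z=[0,1]\times\{|z|\le\rho\}\subset I^*(y_0)$. Identify $Z$ with its image in $M$ under $Y^*(y_0,\cdot)$, and put $h=b(\cdot,y_1)-b(\cdot,y_0)$.

Suppose \eqref{dual} fails. Then for large $k$ the compact set $S$ of maximum points of $h-k|z|^2$ on $Z$ lies in the interior of $Z$. By Lemma~\ref{L:regular}, $(x,y_1)\in R$ for all $x$ in a compact neighborhood of $S$. For these $x$ put $p_i=D_xb(x,y_i)$ and $\eta=p_1-p_0\ne0$. Under either hypothesis, $[p_0,p_1]\subset I(x)$.

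Let $x(t)$ be the $t$-line through $x$, with velocity $\xi$ and covariant acceleration $\ddot x$ at $x$. Then $h_t=\eta\cdot\xi$. The function
\[
a(s)=A(x,p_s)(\xi,\xi)+p_s\cdot\ddot x
\]
is the second derivative of $t\mapsto b(x(t),Y(x,p_s))$ at that point. Since $D_yb(x(t),y_0)$ is affine in $t$, we have $a'(0)=0$. Hence
\[
h_{tt}=a(1)-a(0)-a'(0)=\big[A(x,p_1)-A(x,p_0)-D_pA(x,p_0)\eta\big](\xi,\xi).
\]
The form in brackets is bounded, and is nonnegative on $\eta^\perp$ by {\bf A3W}. So $h_{tt}\ge-C|h_t|$ near $S$.

Fix $L>C$. For small $\varepsilon>0$, the maximum of $h-k|z|^2+\varepsilon e^{Lt}$ is attained near $S$. There $h_t=-\varepsilon Le^{Lt}$ and $h_{tt}\le-\varepsilon L^2e^{Lt}$, a contradiction. This proves \eqref{dual}. Lemma~\ref{L:easy} then gives {\bf A3W} for $c^*$.
\end{proof}

The main step is the next theorem, whose proof occupies Section~\ref{S:convexity}.

\begin{theorem}\label{T:convex}{\bf (A3W and (E) $\Rightarrow$ Convexity)}
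Under {\bf A3W} and {\bf (E)}, every $I(x)$ is convex.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Lemma~\ref{L:easy} we may assume {\bf A3W}, which then holds for $c^*$ too. All $I(x)$ and $I^*(y)$ are convex, either by {\bf (C)} or by Theorem~\ref{T:convex} applied to $c$ and $c^*$. Proposition~\ref{P:dual} for $c^*$ gives {\bf DASM} for $c$. It remains to prove {\bf CSIS}, since the convexity of $J(x)$ then follows from Lemma~\ref{L:easy}.

Let $\phi=\max_\Lambda[b(\cdot,y)-v(y)]$ and $p\in\partial\phi(x)$. Extend $v$ continuously to a compact neighborhood $\Lambda'$ of $\Lambda$. Choose smooth $v_k$ within $1/k$ of $v+k\operatorname{dist}(\cdot,\Lambda)$ on $\Lambda'$. Then
\[
\phi_k=\max_{y\in\Lambda'}\,[b(\cdot,y)-v_k(y)]\longrightarrow\phi
\]
locally uniformly. Take a $C^1$ function $g$ with $Dg(x)=p$ such that $\phi-g$ has a strict local minimum at $x$. Minimizing $\phi_k-g$ near $x$ gives
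\begin{equation}\label{approx}
(x_k,p_k)\to(x,p),\qquad p_k\in\partial\phi_k(x_k).
\end{equation}

For large $k$, the points $y$ which realize $\phi_k(x_k)$ are interior to $\Lambda'$, so $(x_k,y)\in R$ by Lemma~\ref{L:regular}. Therefore $\partial\phi_k(x_k)$ is the convex hull of the corresponding covectors $D_xb(x_k,y)\in I(x_k)$. By {\bf DASM}, the set $I(x_k)\cap\partial^c\phi_k(x_k)$ is convex. Thus $p_k\in I(x_k)$ and
\begin{equation}\label{contact}
y_k:=Y(x_k,p_k)\in G_{\phi_k}(x_k).
\end{equation}

We claim that $p\in J(x)$. By Carath\'eodory's theorem and the compactness of $\Lambda'$, $p$ lies in the convex hull of $J(x)$. This settles the case {\bf (C)}. Under {\bf (E)} we have $\phi_k\le u_0+C$ with $C$ independent of $k$. Testing \eqref{contact} at a zero of $\hat c(\cdot,y_k)$ gives
\[
\hat c(x_k,y_k)\le C+u_0(x_k)-\phi_k(x_k).
\]
So $y_k$ stays in a compact set, and again $p\in J(x)$.

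Now $y_k\to Y(x,p)$, and \eqref{contact} passes to the limit. Hence $p\in\partial^c\phi(x)$.
\end{proof}

\section{Proof of Theorem~\ref{T:convex} {\bf (A3W and (E) $\Rightarrow$ Convexity)}}\label{S:convexity}

We assume {\bf A3W} and {\bf (E)}, and show that the differentials at $x$ of elliptic functions form a convex set which fills $I(x)$. The first two subsections prepare a gluing theorem for elliptic functions. The third proves it and the fourth applies it.

Let $\cX$ be the set of $u\in C^3(M)$ such that $u-u_0$ is constant outside a compact set. Lemmas~\ref{L:global}, \ref{L:soft} and \ref{L:caps} also hold, with the proofs given, if {\bf (E)} is replaced by the compactness of $M$ and $N$. In that case $\cX=C^3(M)$ and we put $u_0=v_0=0$.

\subsection{Elliptic functions and soft maxima}

By Lemma~\ref{L:regular}, a zero $(x,y)$ of $\hat c$ lies in $R$ and satisfies $y=T_{u_0}(x)$ and $x=T^*_{v_0}(y)$. So {\bf (E)} makes $T_{u_0}$ a diffeomorphism onto $N$, and $u_0$ is elliptic by part (a) below.

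\begin{lemma}\label{L:global}{\bf (Local to global)}
Let $u\in\cX$, with $Du$ taking values in $\cU$.
\begin{enumerate}
\item[(a)] If $T_u:M\to N$ is a diffeomorphism, then $u$ is elliptic and each $x$ minimizes $u+c(\cdot,T_u(x))$.
\item[(b)] If $u$ is elliptic, then $T_u$ is a diffeomorphism.
\item[(c)] If $T_u$ is a local diffeomorphism homotopic to a diffeomorphism, then it is a diffeomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $y=T_u(x)$. By properness or compactness, $u+c(\cdot,y)$ has a minimum point $x'$. Lemma~\ref{L:regular} gives $Du(x')\in I(x')$ and $T_u(x')=y$, so $x'=x$. Minimality gives $\nabla^2u\ge A(x,Du)$ at $x$, and the inequality is strict by \eqref{DT}.

(b), (c) In both cases $T_u$ is a local diffeomorphism. If $M$ is not compact, $T_u$ agrees with $T_{u_0}$ outside a compact set. It is therefore proper, hence a covering, and points outside a compact subset of $N$ have exactly one preimage. This proves both statements.

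If $M$ is compact, $T_u$ is again a covering. In (c) it is onto on fundamental groups, so it has one sheet. In (b), suppose that
\[
\{(x,x')\mid x\ne x',\ T_u(x)=T_u(x')\}
\]
is nonempty. It is a compact manifold with local coordinate $y=T_u(x)$. On it, the function $b(x,y)-u(x)-b(x',y)+u(x')$ has differential $D_yb(x,y)-D_yb(x',y)$. At a maximum point we obtain $\Phi(x,Du(x))=\Phi(x',Du(x'))$, which contradicts {\bf B1}.
\end{proof}

Call a convex set $P\subset T^*_xM$ \emph{admissible} if $P\subset\cN$ and, for every $\xi$, the function $A(x,\cdot)(\xi,\xi)$ is convex on each segment in $P$ whose direction annihilates $\xi$. Convex subsets of $I(x)$ are admissible by {\bf A3W}.

\begin{lemma}\label{L:soft}{\bf (Soft maximum)}
Let $\varphi_1,\dots,\varphi_m\in\cX$, $1\le\ell\le m$ and $\delta>0$. Call an index $j$ \emph{active} at $x$ if $\varphi_j(x)\ge\max_{i\le\ell}\varphi_i(x)$. Suppose that at every $x$ the active $\varphi_j$ are elliptic, and that the convex hull $P(x)$ of their differentials is admissible. Let $O\subset\cN$ be an open set containing $I$ and every $P(x)$. Then for all large $K$, uniformly in weights $\alpha_j\in[0,1]$ with $\alpha_1,\dots,\alpha_\ell\ge\delta$, the function
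\[
U=\frac1K\log\sum_j\alpha_je^{K\varphi_j}\in\cX
\]
satisfies $DU\in O$ and $\nabla^2U>A(x,DU)$ as quadratic forms, everywhere on $M$.
\end{lemma}

\begin{proof}
With $\lambda_j=\alpha_je^{K(\varphi_j-U)}$ we have $\sum\lambda_j=1$, $DU=\sum\lambda_jD\varphi_j$, and
\begin{equation}\label{hess}
\nabla^2U(\xi,\xi)=\sum\lambda_j\nabla^2\varphi_j(\xi,\xi)+K\sum\lambda_j\big((D\varphi_j-DU)\cdot\xi\big)^2 .
\end{equation}
Outside a fixed compact set $U-u_0$ is constant, and the conclusion holds there. If the lemma is false, it therefore fails along a sequence with $K\to\infty$ for which the points converge to some $x$ and the $\lambda_j$ converge. The limit of $\lambda_j$ is zero unless $j$ is active at $x$. So $DU$ tends to $p=\sum\lambda_jD\varphi_j(x)\in P(x)\subset O$.

The failure is thus in the Hessian inequality, along unit vectors which we may assume converge to some $\xi$. By \eqref{hess}, $(D\varphi_j(x)-p)\cdot\xi=0$ whenever $\lambda_j>0$. Using \eqref{hess} once more, and then admissibility, we get
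\[
\sum\lambda_j\nabla^2\varphi_j(x)(\xi,\xi)\le A(x,p)(\xi,\xi)\le\sum\lambda_jA(x,D\varphi_j(x))(\xi,\xi).
\]
This contradicts the ellipticity of the active functions.
\end{proof}

\subsection{Tilting a segment excludes conjugate points}

We identify a segment $[p_0,p_1]\subset T_x^*M$ with the triple $(x,p_0,p_1)$, and call it \emph{good} if it lies in $I(x)$. The next lemma is the only place in this section where $n\ge2$ is used.

\begin{lemma}\label{L:tilt}{\bf (No conjugate point at first contact)}
Let $\bar\sigma=(\bar x,p_0,p_1)$ be a segment contained in $\cU$, with distinct endpoints in $I(\bar x)$. Let $\Psi$ be a $C^2$ function near $\bar\sigma$ with $D\Psi(\bar\sigma)\ne0$. Suppose that all segments near $\bar\sigma$ in $\mathcal G=\{\Psi>\Psi(\bar\sigma)\}$ are good. Then $\bar\sigma$ is admissible.
\end{lemma}

\begin{proof}
Since $\bar\sigma$ is a limit of good segments and $A$ is continuous on $\cN$, it suffices to show that $\bar\sigma\subset\cN$. Suppose not. Let $\theta_0\in(0,1)$ be the first parameter for which $\bar z=(\bar x,p_{\theta_0})$ is conjugate, and put $\bar\eta=p_1-p_0$. In a chart, describe nearby segments by pairs $(z,\eta)$, where $z=(x,p)$ and the segment is $\theta\mapsto p+(\theta-\theta_0)\eta$, $0\le\theta\le1$.

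For $(z,\eta)\in\mathcal G$ near $(\bar z,\bar\eta)$, and for $\xi\perp\eta$ with $|\xi|\le2$, consider
\[
F(\theta)=A\big(x,p+(\theta-\theta_0)\eta\big)(\xi,\xi).
\]
This function is convex by {\bf A3W}. It is uniformly bounded at $\theta=0,1$, and uniformly bounded below by {\bf B0} and Lemma~\ref{L:regular}. So it is uniformly bounded, and uniformly Lipschitz near $\theta_0$. Fix a unit vector $\bar\xi\perp\bar\eta$, which exists as $n\ge2$. For each $\theta<\theta_0$, the value $F(\theta)$ converges as $(z,\eta,\xi)\to(\bar z,\bar\eta,\bar\xi)$, because $(\bar x,p_\theta)\in\cN$. The Lipschitz bound gives the same for $F(\theta_0)$. That is,
\begin{equation}\label{limit}
A(z)(\xi,\xi)\ \text{ has a finite limit as }(z,\eta,\xi)\to(\bar z,\bar\eta,\bar\xi),\quad (z,\eta)\in\mathcal G,\ \xi\perp\eta .
\end{equation}

No segment through $\bar z$ is good, so $D_\eta\Psi(\bar z,\bar\eta)=0$. Hence there is a vector $\zeta$ with $D_z\Psi(\bar z,\bar\eta)\zeta>0$. Put $z_\varepsilon=\bar z+\varepsilon\zeta$. Choose a vector $\nu$ and a covector $\omega$ with
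\[
\bar\eta\cdot\nu=1,\qquad\omega\cdot\nu=0,\qquad\omega\cdot\bar\xi=1 .
\]
By Taylor's formula there is $\kappa>0$ such that, for small $\varepsilon>0$ and $s=\kappa\sqrt\varepsilon$, the three segments $(z_\varepsilon,\bar\eta)$ and $(z_\varepsilon,\bar\eta\pm s\omega)$ belong to $\mathcal G$. They pass through the same point, and $\bar\xi\mp s\nu\perp\bar\eta\pm s\omega$. Writing $A_\varepsilon=A(z_\varepsilon)$, we obtain from \eqref{limit}
\[
2s^2A_\varepsilon(\nu,\nu)=\sum_\pm A_\varepsilon(\bar\xi\pm s\nu,\bar\xi\pm s\nu)-2A_\varepsilon(\bar\xi,\bar\xi)\longrightarrow0 .
\]
The form $A_\varepsilon$ is symmetric, bounded below, and bounded on $\bar\eta^\perp$. It follows that $\|A_\varepsilon\|=o(1/\varepsilon)$.

In our chart $(D_pY)^{-1}DY=(-A,\mathrm{Id})+O(1)$, the error coming from Christoffel symbols. Since $Y$ is a submersion at $\bar z$, we conclude that
\[
\|(D_pY(z_\varepsilon))^{-1}\|\le C(1+\|A_\varepsilon\|)=o(1/\varepsilon).
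\]
But $D_pY$ is Lipschitz near $\bar z$ and singular at $\bar z$, so the left side is at least a positive multiple of $1/\varepsilon$. This is a contradiction.
\end{proof}

\subsection{Gluing elliptic functions}

\begin{proposition}\label{P:glue}{\bf (Gluing)}
Let $u\in\cX$ be elliptic, and let $\varphi\in\cX$ be elliptic on $\{\varphi\ge u\}$. Then $[Du(x),D\varphi(x)]$ is good for every $x$ in this set. Consequently, for fixed $\alpha_1,\alpha_2\in(0,1]$ and all large $K$, the function $K^{-1}\log(\alpha_1e^{Ku}+\alpha_2e^{K\varphi})$ is elliptic.
\end{proposition}

\begin{proof}
The second assertion follows from the first by Lemma~\ref{L:soft} with $O=I$. Suppose the first fails at a point $x_0$. The set where $\varphi$ is not elliptic is compact, and $\varphi<u$ on it. So we may add a small positive constant to $\varphi$ and assume $\varphi(x_0)>u(x_0)$.

We first choose an extremal failure. Let $W$ be a relatively compact open set containing the support of $D(\varphi-u)$. Choose $\chi=(\chi_1,\dots,\chi_k)$ in $C_c^\infty(M)$ whose differentials span $T_x^*M$ for all $x\in W$. For $a=(a',a'')\in\R^{2k}$ set
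\[
u^a=u+a'\cdot\chi,\qquad\varphi^a=\varphi+a''\cdot\chi,\qquad\sigma(x,a)=[Du^a(x),D\varphi^a(x)].
\]
Fix $\rho>0$ so small that, for $|a|\le\rho$, the function $u^a$ is elliptic, $\varphi^a$ is elliptic on $\{\varphi^a\ge u^a\}$, and $\sigma(x,a)$ is good for $x\notin W$. From now on $|a|\le\rho$. The set $B$ of pairs $(x,a)$ for which $\sigma(x,a)$ is not good is compact and contains $(x_0,0)$. Put
\[
\Psi(x,a)=\varphi^a(x)-u^a(x)-L|a|^2,\qquad\mu=\max_B\Psi>0,
\]
with $L$ so large that $\Psi<0$ when $|a|=\rho$. On $\{\Psi\ge\mu\}$ we have $|a|<\rho$, and both $u^a$ and $\varphi^a$ are elliptic at $x$.

\begin{claim*}
Let $\Psi(x_1,a)\ge\mu$. Suppose that $\sigma(x,a)$ is admissible for all $x$ with $\Psi(x,a)\ge\Psi(x_1,a)$. Then $\sigma(x_1,a)$ is good, and $\hat c(x_1,Y(x_1,p))\le C$ for all $p\in\sigma(x_1,a)$, with $C$ independent of $(x_1,a)$.
\end{claim*}

To prove the claim, let $\varphi_1=u^a$, and let $\varphi_2$ be $\varphi^a$ minus the constant which makes $\varphi_2(x_1)=\varphi_1(x_1)$. Then $\{\varphi_2\ge\varphi_1\}=\{\Psi(\cdot,a)\ge\Psi(x_1,a)\}$. Fix $\theta_1<1$ and consider
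\[
U_\theta=\frac1K\log\big((1-\theta)e^{K\varphi_1}+\theta e^{K\varphi_2}\big),\qquad0\le\theta\le\theta_1 .
\]
Apply Lemma~\ref{L:soft} with $\ell=1$ and $O=\cN$. By \eqref{DT}, for large $K$ the maps $T_{U_\theta}$ form a homotopy of local diffeomorphisms. Since $U_0=u^a$ is elliptic, they are all diffeomorphisms by Lemma~\ref{L:global}(b),(c). By Lemma~\ref{L:global}(a),
\[
p=DU_\theta(x_1)=(1-\theta)Du^a(x_1)+\theta D\varphi^a(x_1)\in I(x_1),
\]
and $x_1$ minimizes $U_\theta-u_0+\hat c(\cdot,y)$, where $y=Y(x_1,p)$. Comparison with a zero of $\hat c(\cdot,y)$ gives
\[
\hat c(x_1,y)\le\osc(U_\theta-u_0)\le\max\{\osc(u^a-u_0),\osc(\varphi^a-u_0)\}\le C.
\]
As $\theta_1<1$ is arbitrary and $D\varphi^a(x_1)\in I(x_1)$, the claim follows.

The claim applies whenever $\Psi(x_1,a)>\mu$, since all the segments in its hypothesis are then good. Now let $(\bar x,\bar a)$ be any point of $B$ with $\Psi=\mu$. The endpoints of $\sigma(\bar x,\bar a)$ lie in $I(\bar x)$ while the segment does not, so they are distinct. This means that $D_x\Psi(\bar x,\bar a)\ne0$. Thus $\sigma(\bar x,\bar a)$ is a limit of segments with $\Psi>\mu$. By the bound in the claim and properness, their images under $Y$ stay in a compact set. Hence $\sigma(\bar x,\bar a)\subset J\subset\cU$.

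Since $\bar x\in W$, there is a $2n$-dimensional subspace $V\subset\R^{2k}$ such that $\sigma$ maps a neighborhood of $(\bar x,\bar a)$ in $M\times(\bar a+V)$ by a $C^2$ diffeomorphism onto an open set of segments. In this way $\Psi$ becomes a function satisfying the hypotheses of Lemma~\ref{L:tilt}. So $\sigma(\bar x,\bar a)$ is admissible.

We have shown that $\sigma(x,a)$ is admissible on all of $\{\Psi\ge\mu\}$. By the claim it is good on this set, which contradicts the definition of $\mu$.
\end{proof}

\subsection{Elliptic functions fill the injectivity domains}

\begin{lemma}\label{L:caps}{\bf (Elliptic caps)}
Let $p\in I(x_1)$. There are $\varphi_1,\dots,\varphi_m\in\cX$ and $\gamma>0$ such that, with $\varphi=\max_j\varphi_j$, each $\varphi_j$ is elliptic on $\{\varphi_j\ge\varphi-\gamma\}$, and
\[
\varphi_1(x_1)=\varphi(x_1),\qquad D\varphi_1(x_1)=p.
\]
\end{lemma}

\begin{proof}
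The function $h=b(x_1,\cdot)-v_0$ is bounded above, and is $C^3$ near $y_1=Y(x_1,p)$. Take a cutoff $0\le\chi\le1$ with $\chi(y_1)=1$, compactly supported where $h$ is $C^3$. Put
\[
v=v_0+\chi\,(h-\sup h)\in C^3(N),\qquad w(x)=\max_{y\in N}\,[b(x,y)-v(y)].
\]
The maximum is attained, and for $x=x_1$ it is attained at $y_1$.

If $M$ is compact, let $Q=M$. Otherwise $v\le v_0$ gives $w\ge u_0$, so every maximizing pair satisfies $\hat c(x,y)\le\sup(v_0-v)$. By properness, $w$ is continuous and equals $u_0$ outside a compact set $Q\ni x_1$. In both cases the maximizing pairs with $x\in Q$ form a compact set $Z$, and $Z\subset R$ by Lemma~\ref{L:regular}.

For $(x,y)\in Z$, work in charts and let $H=D^2_{xy}b(x,y)$, an invertible matrix. Define, for $x'$ near $x$,
\[
\psi^0(x')=b(x',y')-v(y')-\kappa|x'-x|^2,\qquad y'=y+sH^T(x'-x).
\]
Then $\psi^0(x')\le w(x')-\kappa|x'-x|^2$, with equality at $x$. Also $D\psi^0(x)=D_xb(x,y)$ and
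\[
D^2\psi^0(x)-D^2_{xx}b(x,y)=2sHH^T+O(s^2)-2\kappa\,\mathrm{Id}.
\]
Choose $s$, then $\kappa$, then $r$, small and positive. Then $\psi^0$ is defined and elliptic on $|x'-x|\le2r$. Since $Z$ is compact, finitely many charts suffice and these constants can be chosen independently of $(x,y)$.

Fix $L$ with $u_0-L\le w-1$. Interpolate between $\psi^0$ and $u_0-L$ by a cutoff on $r\le|x'-x|\le2r$. This gives $\psi_{x,y}\in\cX$ with $\psi_{x,y}\le w$. If $0<2\gamma<\min\{\kappa r^2,1\}$, then $\psi_{x,y}$ is elliptic on $\{\psi_{x,y}\ge w-2\gamma\}$.

Finitely many of the open sets $\{\psi_{x,y}>w-\gamma\}$ cover $Q$. Take the corresponding functions, together with $\varphi_1=\psi_{x_1,y_1}$ and, if $M$ is not compact, $u_0$. Their maximum lies between $w-\gamma$ and $w$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:convex}]
Fix $x_1$, and let
\[
E=\{Du(x_1)\mid u\in\cX\text{ is elliptic}\}\subset I(x_1).
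\]
This set is convex. Indeed, normalize two elliptic functions to agree at $x_1$, and apply Proposition~\ref{P:glue} with weights $1-\theta$ and $\theta$. A convex set contains the interior of its closure, so it suffices to show that $E$ is dense in the open set $I(x_1)$.

Given $p\in I(x_1)$, take $\varphi_j$, $\varphi$ and $\gamma$ from Lemma~\ref{L:caps}. Let
\[
\delta=\inf\{\osc(\varphi-u)\mid u\in\cX\text{ is elliptic}\},
\]
which is finite because $u_0$ competes. We claim that $\delta=0$. Otherwise let $\gamma'=\min\{\gamma,\delta\}$, and choose an elliptic $u\in\cX$ with
\[
\varphi-\delta'\le u\le\varphi,\qquad\delta'=\delta+\gamma'/2 .
\]
The function $\psi_j=\varphi_j-\delta'+\gamma'\le\varphi$ is elliptic on $\{\psi_j\ge u\}$, since $\varphi_j\ge\varphi-\gamma$ there. Starting with $U_0=u$, define successively
\[
U_j=K_j^{-1}\log\big(e^{K_jU_{j-1}}+e^{K_j\psi_j}\big)\ge u,\qquad j=1,\dots,m.
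\]
By Proposition~\ref{P:glue}, these functions are elliptic if the $K_j$ are large, and we may also arrange that $\sum_j(\log2)/K_j\le\gamma'/4$. Then
\[
\varphi-\delta'+\gamma'\le U_m\le\varphi+\gamma'/4 .
\]
So $\osc(\varphi-U_m)\le\delta-\gamma'/4$, a contradiction.

Thus there is an elliptic $u\in\cX$ with $\varphi-\gamma\le u<\varphi$. Proposition~\ref{P:glue} applies to $u$ and $\varphi_1$, so $K^{-1}\log(e^{Ku}+e^{K\varphi_1})$ is elliptic for large $K$. Since $\varphi_1(x_1)>u(x_1)$, its differential at $x_1$ tends to $p$. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{T:closed} {\bf (Closed manifolds)}}\label{S:closed}

Lemma~\ref{L:easy} gives $(1)\Rightarrow(2)$, and Theorem~\ref{T:main} gives $(5)\Rightarrow(1)$.

\smallskip
$(2)\Rightarrow(3)$. Lemma~\ref{L:easy} gives {\bf A3W}. Let $p_0\ne p_1$ lie in $I(x)$, and put $\eta=p_1-p_0$, $p=p_\theta$ and $y=Y(x,p)$. For $\eta'$ near $\eta$, the segment $[p-\theta\eta',p+(1-\theta)\eta']$ has its endpoints in a fixed compact subset of $I(x)$. Apply \eqref{dasm} to it. In a chart centered at $x$, this gives
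\begin{equation}\label{upper}
b(\xi,y)\le b(0,y)+p\cdot\xi+C|\xi|^2
\end{equation}
for small $\xi\perp\eta'$. As $\eta'$ varies, these vectors cover a neighborhood of the origin in a cone $|\eta\cdot\xi|\le\varepsilon|\xi|$.

Fix a unit vector $\zeta\perp\eta$. For a large constant $L$, every $\xi$ is the midpoint of the two vectors $\xi\pm L|\xi|\zeta$, and both lie in the cone. By semiconvexity, \eqref{upper} therefore holds for all small $\xi$, with a larger $C$. Lemma~\ref{L:regular} gives $p\in I(x)$.

\smallskip
$(3)\Rightarrow(4)$. The set $I$ is nonempty, by Lemma~\ref{L:regular} at a minimum point of $c$. Take any family given by Lemma~\ref{L:caps}. Since each $I(x)$ is convex, Lemma~\ref{L:soft} applies with $\ell=m$ and $O=I$. It produces an elliptic function.

\smallskip
$(4)\Rightarrow(5)$. Let $u$ be elliptic. By Lemma~\ref{L:global}, $T_u$ is a $C^2$ diffeomorphism, and $v(y)=\max_x[b(x,y)-u(x)]$ is attained at $T_u^{-1}(y)$. Hence $Dv(y)=D_yb(T_u^{-1}(y),y)$ is $C^2$, and the pair $(u,v)$ satisfies {\bf (E)}. \qed

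\begin{proof}[Proof of Corollary~\ref{C:deform}]
We show that the set of $t$ for which {\bf CSIS} holds is open and closed. If $t$ belongs to it, there is an elliptic function $u$ for $c_t$, and $x\mapsto Y_t(x,Du(x))$ is a diffeomorphism. This remains true for nearby parameters. For these, $u$ is elliptic by Lemma~\ref{L:global}(a), and {\bf CSIS} holds by Theorem~\ref{T:closed}.

Now let {\bf CSIS} hold along $t_k\to t$. Let $\phi=\max[f_0,f_1]$ be as in \eqref{dasm} for $c_t$. It is the uniform limit of the $c_{t_k}$-convex functions
\[
\phi_k=\max_{i=0,1}\,[c_t(x,y_i)-c_{t_k}(\cdot,y_i)].
\]
As in \eqref{approx}, there are $(x_k,p_k')\to(x,p_\theta)$ with $p_k'\in\partial\phi_k(x_k)$. The relation $Y_{t_k}(x_k,p_k')\in G_{\phi_k}(x_k)$ passes to the limit and gives \eqref{dasm} for $c_t$. Theorem~\ref{T:closed} concludes the proof.
\end{proof}

\section{Examples}\label{S:examples}

\begin{example}{\bf (Functions of the distance)}
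We prove Corollary~\ref{C:complete}. The cost $f(d)$ is a smooth increasing function of $d^2$, which is locally semiconcave \cite{FF}. So {\bf B0} holds. The map $\mathcal L(v)=f'(|v|)v/|v|$ is a diffeomorphism from $TM$ onto $\cU=\{|p|<\sup f'\}$. Let $g^1$ be the time-one geodesic flow. The first variation formula shows that {\bf B1} holds with $\Phi=-\mathcal L\circ g^1\circ\mathcal L^{-1}$.

A pair in $R$ is joined by a unique minimizing geodesic, which is nonconjugate by Lemma~\ref{L:regular}. So our cut locus is the Riemannian one, and $I(x)$ is the image under $\mathcal L$ of the tangent injectivity domain. Finally, {\bf (E)} holds with $u_0=0$ and $v_0=-f(0)$, because closed balls are compact. Theorem~\ref{T:main} applies.
\end{example}

\begin{example}{\bf (Invariant costs)}
Let $M,N$ be compact, and suppose a group acts transitively on each of them and preserves $c$. Then $c$ attains its minimum on every slice, so {\bf (E)} holds with constant potentials. For such costs {\bf A3W} alone is equivalent to {\bf CSIS}.
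\end{example}

\begin{example}{\bf (Lagrangian actions)}
Let $c_t$ be the minimal action in time $t$ of a smooth autonomous Tonelli Lagrangian on a closed manifold. It satisfies {\bf B0} and {\bf B1}, with $\Phi_t$ the Hamiltonian flow followed by a change of sign; see \cite{FF}. For small $t$ the map $x\mapsto Y_t(x,0)$ is $C^1$-close to the identity, so the zero function is elliptic by Lemma~\ref{L:global}(a). By Theorem~\ref{T:closed} and Corollary~\ref{C:deform}, if $c_t$ satisfies {\bf A3W} for $0<t\le T$, then $c_T$ satisfies {\bf CSIS} and has convex injectivity domains.
\end{example}

The last three examples show that the smooth pair, its properness, and the restriction $n\ge2$ are all needed.

\begin{example}\label{E:torus}{\bf (A3W alone does not imply CSIS)}
Let $\mathbf T=\R/\mathbf Z$. Take a smooth even function $W$ on $\mathbf T$ with $W(z)=7z^2$ for $|z|\le1/4$ and $W\ge7/16$ elsewhere. The cost
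\[
c_1(x,y)=\min_{z\in\mathbf T}\Big[\tfrac12d(x,z)^2+W(z)+\tfrac12d(z,y)^2\Big]
\]
is semiconcave. At a point of differentiability, a minimizer satisfies $z=x+p=y+q$ and $p+q+W'(z)=0$. So {\bf B1} holds with the involution
\[
\Phi(x,p)=\big(x+2p+W'(x+p),\,-p-W'(x+p)\big).
\]
The competitor $z=0$ gives $c_1\le1/4$, so all minimizers have $|z|<1/4$. Hence $D_xY=15$ and $D_pY=16$ on $J$.

On $\mathbf T^n\times\mathbf T^n$ let $c(x,y)=\sum_ic_1(x_i,y_i)$. Then $A=-\frac{15}{16}\mathrm{Id}$ on $I$. So {\bf A3W} holds, and the $c$-sectional curvature even vanishes on all pairs of directions. At $x=(\frac12,\dots,\frac12)$, the nonempty set $J(x)$ is symmetric about $0$, because $c(-x,-y)=c(x,y)$. It does not contain $0$, because $z=\frac12$ is never a minimizer. Thus $J(x)$ is not convex, and {\bf CSIS} fails by Lemma~\ref{L:easy}.
\end{example}

\begin{example}{\bf (Properness)}
Let $c=|x-y|^2/2$ on $\Omega\times\Omega$, where $\Omega\subset\R^n$ is a nonconvex domain. Then {\bf A3W} holds, and the pair $(0,0)$ satisfies all of {\bf (E)} except properness. Here $J(x)=\Omega-x$ is not convex, so {\bf CSIS} fails.
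\end{example}

\begin{example}{\bf (Dimension one)}
Let $g(z)=2z+\sin z$, and on $\R\times\R$ let
\[
c(x,y)=\min_z F_{x,y}(z),\qquad F_{x,y}(z)=\tfrac12(z-x)^2+\tfrac12(g(z)-y)^2 .
\]
This is half the squared distance to the graph of $g$, so it is semiconcave. It satisfies {\bf B1} with $\Phi(x,p)=\big(g(z)+p/g'(z),-p/g'(z)\big)$, where $z=x+p$. If $p\in J(x)$, then $z$ minimizes $F_{x,Y(x,p)}$. Condition {\bf (E)} holds with the pair $(0,0)$, and {\bf A3W} is vacuous.

The graph of $g$ is closed and not convex. By Motzkin's theorem, some point $(x,y)$ has two nearest points on it, with parameters $z_0<z_1$. By analyticity, some $z\in(z_0,z_1)$ does not minimize $F_{x,y}$. For any $y'$,
\[
F_{x,y'}(z)-F_{x,y'}(z_i)=F_{x,y}(z)-F_{x,y}(z_i)-(y'-y)(g(z)-g(z_i)),
\]
which is positive for at least one $i$. So $z-x\notin J(x)$. Yet $z-x$ lies between the subgradients $z_0-x$ and $z_1-x$ of the $c$-convex function $b(\cdot,y)$ at $x$. Hence {\bf CSIS} fails.
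\end{example}

\end{document}
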